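# Torsion in class groups: a power saving independent of the degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a number field of degree $n$ and absolute discriminant $d$. Ellenberg and Venkatesh proved under GRH that the $\ell$-torsion of the class group of $K$ has order $O(d^{1/2-1/(2\ell(n-1))+\varepsilon})$. We remove the factor $n-1$ and go slightly further: the order is $O(d^{1/2-1/(2\ell)-\delta})$ for some $\delta=\delta(n,\ell)>0$. In particular, the 2-torsion is $O(d^{1/4-\delta})$ in every degree. In place of GRH we need only a fixed zero-free half-plane for $\zeta_K$, which recent work supplies for all number fields.

## 1. Introduction

Kılıçer and Streng [KS] solve the CM class number one problem in genus 2 by comparing two estimates. An effective Brauer–Siegel theorem makes the relative class number large. Genus theory shows that the part of it which the type norm fails to detect is small.

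In higher dimension the undetected part can contain torsion that genus theory does not control. The true size of CM class groups, and of Galois orbits of CM points, is therefore tied to the following conjecture of Brumer–Silverman, Duke and Zhang; see [Zh, Ts].

**Conjecture.** If $K$ has degree $n$ and absolute discriminant $d$, then $|\mathrm{Cl}_K[\ell]|\ll_{n,\ell,\varepsilon}d^{\varepsilon}$.

### Previous results

The trivial bound is $d^{1/2+\varepsilon}$. The best general bound is due to Ellenberg and Venkatesh [EV]:

$$|\mathrm{Cl}_K[\ell]|\ll_{n,\ell,\varepsilon} d^{\frac12-\frac1{2\ell(n-1)}+\varepsilon}.\tag{1}$$

They assumed GRH, but only to produce small primes of degree one. Any fixed zero-free half-plane does this equally well; see [FSW]. Following OpenAI's quasi-Riemann hypothesis for Dirichlet $L$-functions [OA], Cureton and Thorner obtained such a half-plane in general.

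**Theorem Q** ([CT, Theorem 1.1]). *For every number field $K$, the function $\zeta_K(s)$ has no zeros with $\operatorname{Re}s>31/32$.*

Liu [Li] gives a wider half-plane. Both are recent preprints, the first accompanied by a Lean formalization. I use Theorem Q as a black box, and only in Corollaries 2 and 4.

Bounds better than (1) were known in the following cases.

- The conjecture holds for $(n,\ell)=(2,2)$ by genus theory, and more generally for prime $\ell$ when the Galois group is an $\ell$-group [KW].
- For $\ell=2$, Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao [B+] obtain the exponent $\frac12-\frac1{2n}$, and $0.2785$ for $n=3,4$.
- For $\ell=3$, [EV] gives $\frac13$ for $n\le3$, and Chan and Koymans [CK] obtain about $0.3193$ for $n=2$.
- There are improvements on average [HP, FW] and for special Galois groups [Wa].
- Assuming the refined Birch–Swinnerton-Dyer conjecture and GRH for elliptic curves over number fields, Shankar and Tsimerman [ST] obtain the exponent $\frac14$ for $\ell\le5$.

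### New results

**Theorem 1.** *For all integers $n\ge2$ and $\ell\ge2$ there is $\delta=\delta(n,\ell)>0$ with the following property. Let $\frac12\le\theta<1$, and let $K$ be a number field of degree $n$ such that $\zeta_K(s)\neq0$ for $\operatorname{Re}s>\theta$. Then*

$$|\mathrm{Cl}_K[\ell]|\ll_{n,\ell,\theta} d^{\frac12-\frac1{2\ell}-\delta}.$$

Together with Theorem Q this gives:

**Corollary 2.** *Every number field $K$ of degree $n$ satisfies $|\mathrm{Cl}_K[\ell]|\ll_{n,\ell} d^{\frac12-\frac1{2\ell}-\delta}$.*

| Case | Previous exponent (up to $\varepsilon$) | New exponent |
|---|---|---|
| $\ell=2$, $n=3,4$ | $0.2785$ | $\frac14-\delta$ |
| $\ell=2$, $n\ge5$ | $\frac12-\frac1{2n}$ | $\frac14-\delta$ |
| $\ell=3$, $n\ge4$ | $\frac12-\frac1{6(n-1)}$ | $\frac13-\delta$ |
| $\ell\ge5$ prime, $n\ge2$ | $\frac12-\frac1{2\ell(n-1)}$ | $\frac12-\frac1{2\ell}-\delta$ |

To my knowledge, every row is new even under GRH for Dedekind zeta functions. The number $\delta$ is effective but very small, and the conjecture remains open.

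The main part of the saving comes from an elementary statement that involves no zeta functions. Say that a prime $\mathfrak p\mid p$ of $K$ has *local degree one* if $K_{\mathfrak p}=\mathbb Q_p$.

**Theorem 3.** *For $n\ge2$ and $k\ge1$ there is $C=C(n,k)$ with the following property. Suppose that a field $K$ of degree $n$ has $M\ge C\log d$ primes of local degree one and norm at most $P$, where $CP^{\ell k^2}\le d^{1/2}$. Then*

$$|\mathrm{Cl}_K[\ell]|\le C\,d^{1/2}(\log d)^{n-1}\,M^{-k^2+(2n+3)k}.$$

We also record the consequence for the CM class number $[I_{K^r}:I_0(\Phi^r)]$ of [KS]. It is of interest when $d_F$ is small compared with $d_K$.

**Corollary 4.** *Let $(K,\Phi)$ be a CM pair of degree $2g$ with maximal real subfield $F$, and let $\tau$ be an embedding of $K$. Let $\ell\ge2$ be such that $\ell(\tau-\bar\tau)$ is an integral combination of Galois conjugates of $\Phi$. (Such an $\ell$ exists exactly when $\Phi$ is nondegenerate.) Then, with $\delta=\delta(2g,\ell)$,*

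$$[I_{K^r}:I_0(\Phi^r)]\gg_{g,\ell} d_K^{\frac1{2\ell}+\frac\delta2}\,d_F^{-1/2}.$$

### The method

As in [EV], we show that the $\ell$-th powers of small ideals occupy many different places in the Arakelov class group. A collision between $\mathfrak a^\ell$ and $\mathfrak b^\ell$ gives a short vector in the lattice $\mathfrak a^{-\ell}$. Ellenberg and Venkatesh take ideals so small that no collision occurs. Ellenberg [El] proposed going further by counting elements of small height.

We instead follow the *linear span* of the short vectors while $\mathfrak a$ is built from many small random primes. This span is a proper subspace of $K$ until $N\mathfrak a$ reaches about $d^{1/(2\ell)}$. It can grow at most $n$ times, so most prime factors of $\mathfrak a$ have no effect on it. We show that such a prime almost never occurs in the denominator of a short vector. Hence colliding ideals share almost all their prime factors, and Theorem 3 follows (§3).

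To pass $d^{1/(2\ell)}$, we replace linear spans by equations of higher degree. This shows that abundant collisions cannot lie on a hypersurface of low degree (§4). The norm form of $\mathfrak a^{-\ell}$ then takes $\ell$-th power values at many small points in general position. The determinant method shows that few forms do so (§5).

### Notation

Let $\tilde K\subset\mathbb C$ be the Galois closure of $K$. The letter $\sigma$ runs over the $n$ embeddings $K\to\tilde K$, and $\|\alpha\|=\max_\sigma|\sigma\alpha|$. For a finite set $S$ of primes of $K$, put $\mathfrak a_S=\prod_{\mathfrak p\in S}\mathfrak p$.

## 2. Preliminaries

### Primes of local degree one

Let $\mathfrak p\mid p$ be a prime of $K$ and $\mathfrak P\mid p$ a prime of $\tilde K$. The number of $\sigma$ with $\sigma^{-1}\mathfrak P=\mathfrak p$ is $[K_{\mathfrak p}:\mathbb Q_p]$. Therefore:

**(F)** If $\mathfrak p$ has local degree one, the $n$ ideals $\sigma(\mathfrak p)\mathcal O_{\tilde K}$ are pairwise coprime.

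If $\zeta_K$ has no zeros with $\operatorname{Re}s>\theta$, then by [FSW, Theorem 1.1] the number of primes of $K$ of norm at most $P$ is

$$\operatorname{Li}(P)+O_\theta\big(P^\theta(\log d+n\log P)\big).$$

At most $O_n(P^{1/2}+\log d)$ of them fail to have local degree one. Thus, for fixed $\eta>0$, for $d$ large in terms of $n,\theta,\eta$, and for $P\ge d^\eta$,

$$\#\{\mathfrak p\text{ of local degree one}: N\mathfrak p\le P\}\gg P/\log P.\tag{2}$$

This is our only use of the zero-free half-plane.

### Cells

The next lemma is the set-up of [EV].

**Lemma 5.** *The nonzero ideals of $\mathcal O_K$ can be partitioned into $V$ classes, called cells, such that*

$$V\cdot|\mathrm{Cl}_K[\ell]|\ll_n d^{1/2}(\log d)^{n-1},\tag{3}$$

*and such that for $\mathfrak a,\mathfrak b$ in the same cell there is $\alpha\in K^\times$ with*

$$\alpha\mathfrak a^\ell=\mathfrak b^\ell,\qquad \tfrac12\le\frac{|\sigma\alpha|}{(N\mathfrak b/N\mathfrak a)^{\ell/n}}\le2\quad\text{for all }\sigma.\tag{4}$$

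*Proof.* Exactly $h_K/|\mathrm{Cl}_K[\ell]|$ ideal classes are $\ell$-th powers. Fix a representative $\mathfrak c$ of each, and write $\mathfrak a^\ell=\beta\mathfrak c$. The vector

$$\big(\log|\sigma\beta|-\tfrac1n\log|N\beta|\big)_\sigma$$

gives a well-defined point of the torus $(\Lambda\otimes\mathbb R)/\Lambda$, where $\Lambda$ is the logarithmic unit lattice. Give this torus the metric induced by the sup norm.

Its volume is $\asymp_n\mathrm{Reg}_K$. The nonzero vectors of $\Lambda$ have length $\gg_n1$, by Northcott's theorem. So a maximal $\frac12\log2$-separated subset has $O_n(\mathrm{Reg}_K)$ points, and the torus can be split into that many pieces of diameter at most $\log2$.

Put two ideals in the same cell if they give the same $\mathfrak c$ and the same piece. The quotient of the two elements $\beta$, multiplied by a suitable unit, satisfies (4). Landau's bound $h_K\mathrm{Reg}_K\ll_n d^{1/2}(\log d)^{n-1}$ gives (3). ∎

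Our task is to bound $V$ from below.

### A lemma on chains of subspaces

The following count of pivotal elements is in the spirit of the Margulis–Russo formula.

**Lemma 6.** *Let $k,w,L$ be positive integers, and put $m=k^2$ and $t=2(w+1)k$. Let $\mathcal P$ be a set of $M\ge m+kL$ elements. For each $S\subset\mathcal P$ with $|S|\le m$, suppose we are given*

- *a subspace $W(S)$ of a fixed $w$-dimensional vector space, and*
- *a set $E(S)\subset\mathcal P$ with $|E(S)|\le L$.*

*Assume that $S\mapsto W(S)$ is increasing, or that it is decreasing. Call $x\in S$ **regular** for $S$ if*

$$W(S\setminus\{x\})=W(S)\quad\text{and}\quad x\notin E(S\setminus\{x\}).$$

*Call $S$ **good** if all but at most $t$ of its elements are regular for $S$. Then for some $j$ with $m-k<j\le m$ there are at least $\frac12(M/m)^{m-k}$ good sets of size $j$.*

*Proof.* Choose distinct $x_1,\dots,x_m\in\mathcal P$ uniformly at random and put $S_j=\{x_1,\dots,x_j\}$. Let $q_j$ be the probability that $x_j$ is not regular for $S_j$.

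The chain $W(S_j)$ changes at most $w$ times. The probability that $x_j\in E(S_{j-1})$ is at most $L/(M-m)\le1/k$. Hence

$$\sum_{m-k<j\le m}q_j\le w+1,$$

and some $j$ in this range has $q_j\le(w+1)/k$.

Given $S_j$, the element $x_j$ is uniformly distributed in $S_j$. So the mean number of irregular elements of a $j$-element set is $jq_j\le(w+1)k=t/2$. By Markov's inequality, at least half of these sets are good. Finally, $\binom Mj\ge(M/j)^j\ge(M/m)^{m-k}$. ∎

## 3. Proof of Theorem 3

For a nonzero integral ideal $\mathfrak a$, let

$$W(\mathfrak a)=\operatorname{span}_{\mathbb Q}\{\alpha\in\mathfrak a^{-\ell}:\|\alpha\|\le2\}\subset K.$$

This space contains $1$, and $W(\mathfrak a)\subset W(\mathfrak a')$ if $\mathfrak a\mid\mathfrak a'$.

**Lemma 7.** *Suppose that $(2\sqrt n)^n(N\mathfrak a)^\ell<d^{1/2}$. There is a set $E(\mathfrak a)$ of $O_n(\log d)$ primes of $K$ with the following property. If $\mathfrak p\notin E(\mathfrak a)$ has local degree one, then every $x\in W(\mathfrak a)\cap(\mathfrak a\mathfrak p)^{-\ell}$ is integral at $\mathfrak p$.*

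*Proof.* Choose a basis $\alpha_1,\dots,\alpha_v$ of $W(\mathfrak a)$ with $\alpha_i\in\mathfrak a^{-\ell}$ and $\|\alpha_i\|\le2$. If $v=n$, Hadamard's inequality gives

$$d^{1/2}(N\mathfrak a)^{-\ell}\le|\det(\sigma\alpha_i)|\le(2\sqrt n)^n,$$

contrary to the hypothesis. So $v<n$.

The matrix $(\sigma\alpha_i)$ has rank $v$. Choose embeddings $\sigma_1,\dots,\sigma_v$ giving a nonzero minor $y_0$, and choose one further embedding $\sigma_0$. Expanding a vanishing determinant of size $v+1$ gives

$$y_0\sigma_0(x)+y_1\sigma_1(x)+\dots+y_v\sigma_v(x)=0\qquad(x\in W(\mathfrak a)),\tag{5}$$

where each $y_i$ is, up to sign, a $v\times v$ minor of $(\sigma\alpha_i)$.

The numbers $(N\mathfrak a)^{\ell v}y_i$ are algebraic integers of $\tilde K$, and all their conjugates are $O_n(d^{n/2})$. Let $E(\mathfrak a)$ consist of the primes of $K$ dividing the nonzero integer

$$N\mathfrak a\cdot N_{\tilde K/\mathbb Q}\big((N\mathfrak a)^{\ell v}y_0\big).$$

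This integer has size $d^{O_n(1)}$, so $|E(\mathfrak a)|\ll_n\log d$.

Now let $\mathfrak p\mid p$ and $x$ be as in the statement. Then $x$ is integral at every prime above $p$ other than $\mathfrak p$. Take a prime $\mathfrak P$ of $\tilde K$ dividing $\sigma_0(\mathfrak p)$. By (F), the numbers $\sigma_1(x),\dots,\sigma_v(x)$ are $\mathfrak P$-integral. All the $y_i$ are $\mathfrak P$-integral, and $y_0$ is a $\mathfrak P$-unit. So (5) shows that $\sigma_0(x)$ is $\mathfrak P$-integral, as required. ∎

*Proof of Theorem 3.* Let $\mathcal P$ be the given set of $M$ primes, and let $m=k^2$. If $C$ is large, Lemma 7 applies to $\mathfrak a_S$ whenever $|S|\le m$. We may then apply Lemma 6 with

$$W(S)=W(\mathfrak a_S),\qquad E(S)=E(\mathfrak a_S)\cap\mathcal P,\qquad w=n.$$

We obtain at least $\frac12(M/m)^{m-k}$ good sets of one size $j$.

Consider those good sets of size $j$ whose ideals lie in a given cell. Among them choose $S$ with $N\mathfrak a_S$ largest, and let $S'$ be any other. By (4), there is $\alpha$ with

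$$(\alpha)=(\mathfrak a_{S'}/\mathfrak a_S)^\ell,\qquad\|\alpha\|\le2.$$

Thus $\alpha\in W(S)\cap\mathfrak a_S^{-\ell}$.

If $\mathfrak p$ is regular for $S$, then $\alpha\in W(S\setminus\{\mathfrak p\})$. Lemma 7, applied to $\mathfrak a_{S\setminus\{\mathfrak p\}}$, shows that $\alpha$ is integral at $\mathfrak p$. This forces $\mathfrak p\in S'$.

So $S'$ consists of the regular elements of $S$ and at most $t=2(n+1)k$ further primes. Each cell therefore accounts for at most $M^t$ good sets, and

$$V\gg_k M^{m-k-t}=M^{k^2-(2n+3)k}.$$

Now use (3). ∎

Under the hypothesis of Theorem 1, take $P=(d^{1/2}/C)^{1/(\ell k^2)}$, use (2), and let $k$ be large. This already gives

$$|\mathrm{Cl}_K[\ell]|\ll_{n,\ell,\theta,\varepsilon}d^{\frac12-\frac1{2\ell}+\varepsilon}.$$

The next two sections replace $+\varepsilon$ by $-\delta$.

## 4. Many cells or many dense ideals

Number the embeddings $\sigma_1,\dots,\sigma_n$. For $\alpha\in K^\times$, a fractional ideal $\mathfrak a$, and $c\in\mathbb Z^n$, write

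$$\vec\alpha=(\sigma_1\alpha,\dots,\sigma_n\alpha),\qquad\alpha^{[c]}=\prod_i(\sigma_i\alpha)^{c_i},\qquad\mathfrak a^{[c]}=\prod_i\big(\sigma_i(\mathfrak a)\mathcal O_{\tilde K}\big)^{c_i}.$$

For an integral ideal $\mathfrak a$ and $\rho\ge1$, put

$$Z(\mathfrak a,\rho)=\{\alpha\in K^\times:\ \|\alpha\|\le\rho,\ \ \alpha\mathfrak a^\ell=\mathfrak b^\ell\text{ for some integral ideal }\mathfrak b\}.$$

This set contains $1$ and lies in $\mathfrak a^{-\ell}$. It can only grow when $\rho$ increases or $\mathfrak a$ is replaced by a multiple.

Fix $D\ge1$. The forms of degree $D$ in $\tilde K[T_1,\dots,T_n]$ make up a space of dimension $s=\binom{n+D-1}{D}$. Let $U(\mathfrak a,\rho)$ be the subspace of forms that vanish at $\vec\alpha$ for all $\alpha\in Z(\mathfrak a,\rho)$. Call $\mathfrak a$ **$(D,\rho)$-dense** if $U(\mathfrak a,\rho)=0$. Let $A_{D,\rho}(X)$ be the number of such ideals of norm at most $X$.

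**Proposition 8.** *Given $n$, $D$ and $\varepsilon>0$, there is $\rho\ge1$ such that, for $K$ as in Theorem 1 and $d^{1/(2\ell)}\le X\le d$,*

$$V+A_{D,\rho}(X)\gg_{n,\ell,\theta,D,\varepsilon}X^{1-\varepsilon}.$$

*Proof.* We may assume that $\varepsilon<1$ and that $d$ is large. Fix $k>(2s+3)/\varepsilon$ and put

$$m=k^2,\qquad t=2(s+1)k,\qquad\rho=4^m.$$

Note that $m-k>t$. Let $\mathcal P$ be the set of primes of local degree one and norm at most $X^{1/m}$. By (2), $M=|\mathcal P|\gg X^{1/m}/\log d$.

For $S\subset\mathcal P$ with $|S|\le m$, put $U(S)=U(\mathfrak a_S,4^{|S|})$. This is a decreasing function of $S$.

*Step 1: an ideal attached to $S$.* If $U(S)=0$, set $E(S)=\emptyset$. Suppose now that $U(S)\ne0$.

Fix a total order on the monomials of degree $D$. Let $f_S\in U(S)$ be the monic form whose leading monomial is as small as possible. It is unique, because the difference of two such forms would have a smaller leading monomial. Since $f_S(1,\dots,1)=0$, it has at least two terms:

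$$f_S=T^a+\gamma T^b+(\text{smaller terms}),\qquad a\neq b,\quad\gamma\ne0.$$

Define a fractional ideal of $\tilde K$ by

$$\mathfrak c(S)=\gamma\,\mathfrak a_S^{[\ell(a-b)]}.$$

Let $E(S)$ be the set of $\mathfrak p\in\mathcal P$ such that $\mathfrak c(S)$ has nonzero valuation at some prime of $\tilde K$ with the same residue characteristic as $\mathfrak p$.

The non-leading coefficients of $f_S$ are the unique solution of the linear equations $f_S(\vec\alpha)=0$, for $\alpha\in Z(\mathfrak a_S,4^{|S|})$. Multiply these equations by $(N\mathfrak a_S)^{\ell D}$. Their coefficients become algebraic integers whose conjugates have size at most $(\rho X^\ell)^D$. By Cramer's rule, $\gamma$ is a quotient of two nonzero integers of $\tilde K$ of norm $d^{O(1)}$. Hence $|E(S)|\le L$ for some $L\ll\log d$ independent of $S$.

Apply Lemma 6 to $U(S)$ and $E(S)$, with $w=s$. It gives $\gg M^{m-k}$ good sets of one size $j>t$. Each has at least one regular element. At most $A_{D,\rho}(X)$ of them have $U(S)=0$. Let $\mathcal G$ be the collection of the others.

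*Step 2: if $S\in\mathcal G$ and $\mathfrak p$ is regular for $S$, then $\mathfrak p\in E(S)$.* We have $f_S=f_{S\setminus\{\mathfrak p\}}$, so

$$\mathfrak c(S)=\mathfrak c(S\setminus\{\mathfrak p\})\cdot\mathfrak p^{[\ell(a-b)]}.$$

Let $p$ be the rational prime below $\mathfrak p$. The first factor is trivial above $p$, because $\mathfrak p\notin E(S\setminus\{\mathfrak p\})$. The second is nontrivial above $p$, by (F) and because $a\ne b$.

*Step 3: $E(S)$ is constant on subcells.* Split each cell into subcells according to the integer part of $\frac\ell n\log_2N\mathfrak a$. The ideals of norm at most $X$ occupy $O(V\log d)$ subcells.

Let $S,S'\in\mathcal G$ have their ideals in the same subcell. By (4), there is $\alpha$ with

$$\alpha\mathfrak a_S^\ell=\mathfrak a_{S'}^\ell,\qquad\tfrac14\le|\sigma\alpha|\le4\quad\text{for all }\sigma.$$

Then $\alpha Z(\mathfrak a_{S'},4^{j-1})\subset Z(\mathfrak a_S,4^j)$. So the substitution

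$$f\mapsto f(\sigma_1(\alpha)T_1,\dots,\sigma_n(\alpha)T_n)$$

maps $U(S)$ into $U(\mathfrak a_{S'},4^{j-1})$. If $\mathfrak p$ is regular for $S'$, then

$$U(S')\subset U(\mathfrak a_{S'},4^{j-1})\subset U(S'\setminus\{\mathfrak p\})=U(S').$$

Thus the substitution maps $U(S)$ into $U(S')$. By symmetry, it is a bijection between these spaces.

The substitution multiplies each monomial by a nonzero scalar. Hence $f_{S'}$ has the same exponents $a,b$ as $f_S$, and its second coefficient is $\gamma\alpha^{[b-a]}$. It follows that

$$\mathfrak c(S')=\gamma\,\alpha^{[b-a]}(\alpha\mathfrak a_S^\ell)^{[a-b]}=\mathfrak c(S).$$

In particular, $E(S')=E(S)$.

*Step 4: counting.* By Steps 2 and 3, the members of $\mathcal G$ belonging to one subcell have all their regular elements in a common set of size at most $L$. So there are at most $(L+1)^m(M+1)^t$ of them. Therefore

$$M^{m-k}\ll A_{D,\rho}(X)+V(\log d)^{m+1}M^t.$$

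This gives $V+A_{D,\rho}(X)\gg X^{1-(2s+3)/k}(\log d)^{-2m-1}\gg X^{1-\varepsilon}$. ∎

## 5. Dense ideals are rare

We use the determinant method of Bombieri–Pila and Heath-Brown [HB]. It was extended to general varieties by Broberg [Br] and Salberger. The uniform statement we need is in Chen [Ch, Theorem A].

**Theorem D.** *Let $Y\subset\mathbb P^{s-1}_{\mathbb Q}$ be an integral closed subvariety of dimension $i\ge1$ and degree $a$, and let $\varepsilon>0$. The rational points of $Y$ of height at most $H$ lie on*

$$O_{s,a,\varepsilon}\big(H^{(i+1)a^{-1/i}+\varepsilon}\big)$$

*hypersurfaces over $\mathbb Q$ of degree $O_{s,a,\varepsilon}(1)$, none of which contains $Y$.*

(The singular points, which are often excluded from the statement, lie on one further hypersurface of bounded degree.)

Let $\mathcal F$ be the space of forms of degree $n$ in $n$ variables, and put $r=\dim\mathcal F-1$. Fix an integer $e=e(n)$ with

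$$(r+1)e^{-1/r}<\frac1{2r}.\tag{6}$$

From now on, let

$$D=n(e^2+2\ell e),\qquad s=\binom{n+D-1}{D}.$$

Suppose that $x_1,\dots,x_s\in\mathbb Q^n$ are points such that

$$\text{no nonzero complex form of degree at most }D\text{ vanishes at all the }x_i.\tag{7}$$

Fix signs $\epsilon_1,\dots,\epsilon_s$. Let $Y\subset\mathbb P^{s-1}$ be the set of points $[z_1:\dots:z_s]$ for which there is $F_z\in\mathcal F$ with

$$F_z(x_i)=\epsilon_iz_i^\ell\qquad(1\le i\le s).$$

By (7), $F_z$ is unique. It is nonzero, and its coefficients are linear in the $z_i^\ell$.

The set $Y$ is cut out by at most $s$ equations of degree $\ell$ over $\mathbb Q$. The map $z\mapsto[F_z]$ to $\mathbb P(\mathcal F)$ has finite fibres, so $\dim Y\le r$. Let $Y^\circ\subset Y$ be the open subset on which $F_z$ is squarefree.

The next lemma is a relative of Büchi's problem over function fields; compare [Vo]. It is where we use $\ell\ge2$.

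**Lemma 9.** *No irreducible complex curve in $Y$ of degree at most $e$ meets $Y^\circ$.*

*Proof.* Let $\Gamma$ be the normalization of an irreducible curve in $Y$ of degree at most $e$. Its genus $g$ satisfies $2g-2\le e^2$. Let $\mathcal L$ be the pullback of $\mathcal O(\ell)$ to $\Gamma$. It is base-point free, of degree $\kappa$ with $2\le\kappa\le\ell e$. Put $\mathcal H=H^0(\Gamma,\mathcal L)$.

The sections with a multiple zero form a hypersurface in $\mathbb P(\mathcal H)$. Indeed, this locus is the preimage of the diagonal divisor of the smooth variety $\operatorname{Sym}^\kappa\Gamma$. It is a proper subset by Bertini's theorem, and it is nonempty because it contains some $z_i^\ell$.

By the Riemann–Hurwitz formula, a general pencil meets this hypersurface in at most $2g-2+2\kappa\le e^2+2\ell e$ points. So it is the zero set of a form $\Delta$ on $\mathcal H$ of positive degree at most $e^2+2\ell e$.

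For $x\in\mathbb C^n$, the expression $z\mapsto F_z(x)$ defines a section $F(x)\in\mathcal H$. The function $x\mapsto\Delta(F(x))$ is a form of degree at most $D$. It vanishes at each $x_i$, because $F(x_i)=\epsilon_iz_i^\ell$ is either zero or has a multiple zero. By (7), it vanishes identically. So $F(x)$ has a multiple zero for general $x$.

Consider the divisor $\{F_z(x)=0\}$ on $\Gamma\times\mathbb P^{n-1}$. We have shown that its general fibre over $\mathbb P^{n-1}$ is not reduced. In characteristic zero, this implies that the divisor has a multiple component.

That component is not of the form $\{z\}\times\mathbb P^{n-1}$, since $F_z\neq0$ for every $z$. It therefore maps onto $\Gamma$ and cuts out a nonzero divisor on every $\{z\}\times\mathbb P^{n-1}$. Hence every $F_z$ has a repeated factor, and the curve misses $Y^\circ$. ∎

**Lemma 10.** *The set $Y^\circ$ has $O_{n,\ell}(H^{1/2})$ rational points of height at most $H$, uniformly in the $x_i$.*

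*Proof.* Let $Y'\subset Y$ be an integral closed subvariety over $\mathbb Q$ that meets $Y^\circ$ and has dimension $i\ge1$. Cutting it with $i-1$ general hyperplanes gives a curve of degree at most $\deg Y'$ that meets $Y^\circ$. So $\deg Y'>e$, by Lemma 9.

Suppose also that $\deg Y'=O_{n,\ell}(1)$. By Theorem D, (6) and Bézout's theorem, the rational points of $Y'$ of height at most $H$ lie on $O_{n,\ell}(H^{1/(2r)})$ integral subvarieties of dimension $i-1$ and degree $O_{n,\ell}(1)$.

Start with the components of $Y$, whose number and degrees are $O_{n,\ell}(1)$. Repeat the step above, each time discarding the subvarieties that miss $Y^\circ$. After at most $r$ steps we are left with $O_{n,\ell}(H^{1/2})$ points. ∎

**Proposition 11.** *Let $K$ be any number field of degree $n$, let $\rho\ge1$, and suppose that $B=X^\ell d^{-1/2}\ge1$. Then*

$$A_{D,\rho}(X)\ll_{n,\ell,\rho}X^{2/3}B^{ns+1}.$$

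*Proof.* Let $\mathfrak a$ be $(D,\rho)$-dense, with $N\mathfrak a\le X$. The evaluations at the points $\vec\alpha$, for $\alpha\in Z(\mathfrak a,\rho)$, span the dual of the space of forms of degree $D$. Choose $\alpha_1=1,\alpha_2,\dots,\alpha_s\in Z(\mathfrak a,\rho)$ whose evaluations form a basis of this dual.

These elements span $K$ over $\mathbb Q$, since otherwise the $D$-th power of a linear form would vanish on them. Reorder them, keeping $\alpha_1=1$, so that $\alpha_1,\dots,\alpha_n$ is a basis of $K$. Let $x_i\in\mathbb Q^n$ be the coordinate vector of $\alpha_i$ in this basis. Then (7) holds.

The determinant of any $n$ of the $\alpha_i$, taken with respect to a $\mathbb Z$-basis of $\mathfrak a^{-\ell}$, is an integer. By Hadamard's inequality, its absolute value is at most

$$(\rho\sqrt n)^n(N\mathfrak a)^\ell d^{-1/2}\ll B.$$

In particular, $u=[\mathfrak a^{-\ell}:\mathbb Z\alpha_1+\dots+\mathbb Z\alpha_n]\ll B$. By Cramer's rule, each $ux_i$ is an integer vector of size $O(B)$.

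Let $\epsilon_i$ be the sign of $N\alpha_i$. There are $O(B^{ns+1})$ possibilities for the data $(u,(x_i),(\epsilon_i))$. We fix these data and count the ideals that give rise to them.

Consider the norm form

$$F(T)=(N\mathfrak a)^\ell\prod_\sigma\big(T_1\sigma\alpha_1+\dots+T_n\sigma\alpha_n\big).$$

Its linear factors are independent, so it is squarefree. Write $\alpha_i\mathfrak a^\ell=\mathfrak b_i^\ell$ and $z_i=N\mathfrak b_i$. Then

$$F(x_i)=\epsilon_iz_i^\ell,\qquad1\le z_i\le\rho^nX,\qquad z_1=N\mathfrak a.$$

So $[z_1:\dots:z_s]$ is a rational point of $Y^\circ$ of height $O(X)$. By Lemma 10, there are $O(X^{1/2})$ possibilities for this point.

The point determines $F$ up to a scalar, and we claim that it determines $F$ up to sign. For a product of $n$ linear forms in $n$ variables, consider the absolute value of the determinant of their coefficients. It depends only on the product, and it is multiplied by $|c|$ when the product is multiplied by $c$. For $F$ it equals

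$$(N\mathfrak a)^\ell\,\big|\det(\sigma\alpha_i)_{\sigma,\,i\le n}\big|=u\,d^{1/2},$$

which is fixed and nonzero. This proves the claim.

Hence the point determines $N\mathfrak a=|F(x_1)|^{1/\ell}$. By the divisor bound, $O_n(X^{1/6})$ ideals have a given norm at most $X$. Multiplying the three counts gives the result. ∎

## 6. Proofs of Theorem 1 and Corollary 4

*Proof of Theorem 1.* Take $D$ and $s$ as in §5. They depend only on $n$ and $\ell$. Put

$$\lambda=\Big(2\ell-\frac1{3(ns+1)}\Big)^{-1}>\frac1{2\ell},\qquad X=d^\lambda.$$

Then $B=X^\ell d^{-1/2}$ satisfies $B^{ns+1}=X^{1/6}$.

Let $0<\varepsilon<\frac16$, and take $\rho$ from Proposition 8. Proposition 11 gives $A_{D,\rho}(X)\ll X^{5/6}$. For large $d$, Proposition 8 therefore gives $V\gg X^{1-\varepsilon}$. By (3),

$$|\mathrm{Cl}_K[\ell]|\ll d^{\frac12-\lambda(1-\varepsilon)}(\log d)^{n-1}.$$

So the theorem holds with any positive $\delta<\lambda-\frac1{2\ell}$. ∎

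*Proof of Corollary 4.* For an integral combination $\mu=\sum\mu_\sigma\sigma$ of embeddings and an ideal $\mathfrak c$ of $\tilde K$, put

$$R_\mu(\mathfrak c)=\prod_\sigma\big(\sigma^{-1}N_{\tilde K/\sigma K}\,\mathfrak c\big)^{\mu_\sigma}.$$

Then $R_\Phi(\mathfrak c)$ is the reflex type norm of $N_{\tilde K/K^r}\mathfrak c$. Moreover, $R_{\omega\Phi}(\mathfrak c)=R_\Phi(\omega^{-1}\mathfrak c)$ for $\omega\in\operatorname{Gal}(\tilde K/\mathbb Q)$.

By the hypothesis on $\ell$, the ideal $(\mathfrak a/\bar{\mathfrak a})^\ell$ is therefore a reflex type norm whenever $\mathfrak a=R_\tau(\mathfrak c)$. By class field theory, the classes of these ideals $\mathfrak a$ form a subgroup of index $O_g(1)$ in $\mathrm{Cl}_K$. By the ambiguous class number formula, the kernel of $\mathfrak a\mapsto\mathfrak a/\bar{\mathfrak a}$ on $\mathrm{Cl}_K$ has order $O_{g,\varepsilon}(h_Fd_K^\varepsilon)$.

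The group $I_{K^r}/I_0(\Phi^r)$ maps onto the group of classes of reflex type norms. Hence

$$[I_{K^r}:I_0(\Phi^r)]\gg_{g,\varepsilon}\frac{h_K}{h_F\,d_K^\varepsilon\,|\mathrm{Cl}_K[\ell]|}.$$

Since $\mathrm{Reg}_K\asymp_g\mathrm{Reg}_F$, the Brauer–Siegel theorem in fixed degree gives $h_K/h_F\gg_{g,\varepsilon}(d_K/d_F)^{1/2}d_K^{-\varepsilon}$. Now apply Corollary 2 and take $\varepsilon=\delta/4$. ∎
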